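\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the coupled mode equations]{Sharp non-uniqueness for the nonlinear coupled mode equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that uniqueness fails below $H^{1/2}(\R)$ for the nonlinear coupled mode equations, that is, for the massive Dirac equation on the line with self- and cross-phase modulation. We construct arbitrarily small data with uncountably many solutions, all of which are continuous in $H^s$ for every $s<1/2$ and are limits of smooth solutions. In particular, unlike the massive Thirring model, these equations are ill-posed in the charge class $L^2(\R)$. For data in $H^{1/2}(\R)$ the solution is unique.
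\end{abstract}

\maketitle

\section{Introduction}

The nonlinear coupled mode equations describe two counter-propagating waves in a periodic medium:
\begin{equation}
\label{eq:CME}
\left\{ \begin{array}{rl}
i(\partial_t+\partial_x) u &= v + (\alpha |u|^2 + \beta |v|^2) u, \\
i(\partial_t-\partial_x) v &= u + (\alpha |v|^2 + \beta |u|^2) v, \quad (t,x) \in \R \times \R, \\
(u,v)(0) &= \psi_0 \in H^s(\R;\C^2).
\end{array} \right.
\end{equation}
Here $\alpha,\beta \in \R$, and we write $\psi=(u,v)$. This is a cubic Dirac equation in one dimension, in which the linear coupling is the mass term. For $\beta=2\alpha$ it is the standard model for fiber Bragg gratings \cite{deSterkeSipe1994}, which was rigorously justified by Goodman--Weinstein--Holmes \cite{GoodmanWeinsteinHolmes2001}. For $\beta=\alpha$ the nonlinearity is the Kerr nonlinearity $\alpha|\psi|^2\psi$, and for $\alpha=0$ we obtain the massive Thirring model.

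Smooth solutions conserve the charge $\|\psi(t)\|_{L^2}^2$, and $L^2(\R)$ is the scaling critical space of the massless equation. Since the cubic terms only rotate phases, the $L^\infty$-norm grows at most exponentially. Hence \eqref{eq:CME} is globally well-posed for $s>\frac12$; see \cite{Delgado1978,GoodmanWeinsteinHolmes2001} and Pelinovsky's survey \cite{Pelinovsky2011}.

\medskip

The results at lower regularity use a null structure: every cubic term has to contain both $u$ and $v$. Selberg--Tesfahun \cite{SelbergTesfahun2010} showed local well-posedness of the Thirring model for $s>0$, and Candy reached the charge class:

\begin{theorem}[{\cite{Candy2011}}]
\label{thm:Candy}
Let $\alpha=0$ and $s \geq 0$. Then \eqref{eq:CME} is globally well-posed in $H^s(\R)$.
\end{theorem}

For the Gross--Neveu model, which has the same null structure, we refer to Huh--Moon \cite{HuhMoon2015} and Zhang--Zhao \cite{ZhangZhao2015}.

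To our knowledge it has remained open whether \eqref{eq:CME} generates a flow on the charge class when $\alpha \neq 0$. There is some reason to expect that it does. Without the mass term, $|u|$ and $|v|$ are transported, the phases are found by integration, and the resulting flow is continuous on $L^2(\R)$. The term $|u|^2u$ can inflate $H^s$-norms for $0<s<\frac12$, as in the work of Christ--Colliander--Tao \cite{ChristCollianderTao2003}; see also Shen--Wang \cite{ShenWang2026} for the hyperbolic Schr\"odinger equation. But this effect is compatible with uniqueness and with continuity in $L^2$. The mass term, in turn, is a bounded operator on every Lebesgue and Sobolev space.

We show that the two terms together destroy uniqueness, at every Sobolev regularity below $\frac12$:

\begin{theorem}
\label{thm:Main}
Let $\alpha \neq 0$, $\beta \in \R$, $s_0<\frac12$, and $\varepsilon>0$. There is a compactly supported $\psi_0 \in \bigcap_{s<1/2} H^s(\R)$ with $\|\psi_0\|_{H^{s_0}}<\varepsilon$, and there are solutions
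\begin{equation*}
\psi^c \in \bigcap_{s<1/2} C([0,\tfrac14],H^s(\R)), \qquad c \in [0,1],
\end{equation*}
to \eqref{eq:CME} with $\psi^c(0)=\psi_0$, which have the following properties:
\begin{itemize}
\item[(i)] If $c \neq c'$, then $\psi^c$ and $\psi^{c'}$ do not coincide on any interval $[0,T]$, $T>0$.
\item[(ii)] Every $\psi^c$ is the limit in $C([0,\frac14],L^2)$ of smooth solutions whose data lie in $C_c^\infty(\R)$ and converge to $\psi_0$ in $H^s$ for all $s<\frac12$. In particular, $\psi^c$ conserves the charge.
\end{itemize}
\end{theorem}

The solutions lie in $C([0,\frac14],L^r)$ for all $2 \le r<\infty$. So the cubic terms are ordinary products, and \eqref{eq:CME} holds in the sense of distributions. The following is immediate from (i) and (ii), and it includes the charge class $s=0$.

\begin{corollary}
Let $\alpha \neq 0$, $s<\frac12$, and $T>0$. The data-to-solution mapping of \eqref{eq:CME}, defined for data in $C_c^\infty(\R)$, has no continuous extension to any neighborhood of the origin in $H^s(\R)$, even as a map into $\mathcal{D}'((0,T) \times \R)$.
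\end{corollary}

The range of regularities in Theorem \ref{thm:Main} is sharp. This follows from the classical argument of Yudovich \cite{Yudovich1963}:

\begin{proposition}
\label{prop:Endpoint}
Let $\psi_0 \in H^{1/2}(\R)$ and $T>0$. Then \eqref{eq:CME} has exactly one distributional solution in $C([0,T],L^2) \cap L^3([0,T] \times \R)$. The data-to-solution mapping is continuous from $H^{1/2}$ to $C([0,T],L^2)$.
\end{proposition}

\begin{remark}
Thus uniqueness holds for all data in $H^s(\R)$ if and only if $s \geq \frac12$. We do not claim that $H^{1/2}$-regularity persists. Since the solutions in Theorem \ref{thm:Main} are supported in $|x| \le \frac12$, the theorem also holds on the circle.
\end{remark}

For the proof of Theorem \ref{thm:Main} we pass a perturbation through a chain of unstable waves, which act on shorter and shorter time intervals as the frequency increases. The idea that errors can travel from infinitely small scales to the unit scale in finite time goes back to Lorenz \cite{Lorenz1969}. In fluid dynamics, instability was used to obtain non-uniqueness for forced equations by Vishik \cite{Vishik2018} and Albritton--Bru\'e--Colombo \cite{AlbrittonBrueColombo2022}. Coiculescu--Palasek \cite{CoiculescuPalasek2025} obtained non-uniqueness without forcing from a cascade through lacunary scales. The instability we use is the modulational instability of plane wave solutions to \eqref{eq:CME}, which is well known in optics \cite{deSterke1998}.

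The main point of the construction is to place many of these plane waves \emph{exactly} inside one solution, without a force. We achieve this by prescribing them along a timelike curve and solving the equation sideways.

\medskip

\emph{Outline of the paper.} Section \ref{section:Preliminaries} contains the basic estimates for bounded solutions and an overview of the argument. In Section \ref{section:Chain} we construct finite chains of plane waves and follow a perturbation through them. In Section \ref{section:Sobolev} we prove Sobolev bounds which do not depend on the length of the chain. Theorem \ref{thm:Main} follows by compactness in Section \ref{section:Conclusion}. Proposition \ref{prop:Endpoint} is proved in the Appendix.

\medskip

\textbf{Basic notations:}
\begin{itemize}
\item $A \lesssim B$ and $A=O(B)$ mean $|A| \le CB$ with $C$ depending only on $\alpha$ and $\beta$. We write $\lesssim_s$ if $C$ also depends on $s$.
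\item For a function $b$ on an interval, $\|b\|_{BV}$ is the sum of $\sup|b|$ and the total variation of $b$.
\item For bounded functions $b,\tilde b$ on an interval we let
\begin{equation*}
d(b,\tilde b) = \int |b-\tilde b| + \int \big| |b|^2-|\tilde b|^2 \big|.
\end{equation*}
\end{itemize}

\section{Preliminaries}
\label{section:Preliminaries}

\subsection{Initial reductions}

The substitution $(u,v) \mapsto (\bar u,-\bar v)$ changes the signs of $\alpha$ and $\beta$. After multiplying $\psi$ by a constant, we can therefore suppose that $\alpha=1$. In the null coordinates $p=\frac{t-x}{2}$, $q=\frac{t+x}{2}$ the equations read
\begin{equation}
\label{eq:Null}
i\partial_q u = v + (|u|^2+\beta|v|^2)u, \qquad i\partial_p v = u + (|v|^2+\beta|u|^2)v.
\end{equation}
They are invariant under exchanging $(u,p)$ with $(v,q)$. We call the vertical lines $p=\text{const}$ \emph{$u$-rays} and the horizontal lines $q=\text{const}$ \emph{$v$-rays}.

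A \emph{bounded solution} on a closed convex set is a pair of bounded Borel functions which satisfy, in integrated form, the first equation on every $u$-ray and the second equation on every $v$-ray. For such solutions we have
\begin{equation}
\label{eq:Modulus}
\partial_q |u|^2 = 2\Im(\bar u v) = -\partial_p |v|^2, \qquad \big|\partial_q |u|\big| \le |v|, \qquad \big|\partial_p|v|\big| \le |u|.
\end{equation}
We denote
\begin{equation*}
\Sigma = \{0 \le p+q \le \tfrac12\}, \qquad D(p_0,q_0) = \Sigma \cap \{p \le p_0, \ q \le q_0\}.
\end{equation*}

\subsection{Bounded solutions}

In one space dimension, data can be prescribed on timelike as well as on spacelike curves.

\begin{lemma}
\label{lem:Existence}
Let $\gamma:A \to B$ be a homeomorphism of compact intervals of length at most $\frac12$. For any bounded Borel data $(u,v)$ on the graph of $\gamma$, there is a unique bounded solution on $A \times B$. The same holds on $\Sigma$ and on $D(p_0,q_0)$ for data on the line $p+q=0$. The supremum of $\max(|u|,|v|)$ is at most twice that of the data.
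\end{lemma}

\begin{proof}
In the second case let $\gamma(p)=-p$. Multiply the cubic terms by a smooth real cutoff in $|u|^2+|v|^2$, which makes them globally Lipschitz. Let
\begin{equation*}
\delta(p,q)=|q-\gamma(p)|+|p-\gamma^{-1}(q)|.
\end{equation*}
Since $\gamma$ is monotone, $\delta(p,q') \le \delta(p,q)-|q-q'|$ for $q'$ between $\gamma(p)$ and $q$, and likewise on $v$-rays. So the Picard iteration is a contraction in the supremum norm with weight $e^{-\Lambda\delta}$ for large $\Lambda$. The modified equation still satisfies \eqref{eq:Modulus}, and all rays have length at most $\frac12$. This gives the claimed supremum bound, so the cutoff can be removed. Uniqueness follows from the same contraction.
\end{proof}

By uniqueness, the solution on the rectangle spanned by a subarc of the graph depends only on the data on this subarc.

\begin{lemma}
\label{lem:Envelope}
Let $(u,v)$ be a bounded solution on a convex set in which all rays have length at most $\frac12$. Suppose that every $u$-ray contains a point with $|u| \le f(p)$, and every $v$-ray contains a point with $|v| \le g(q)$. Let $L=\|f\|_{L^1}+\|g\|_{L^1}$. Then
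\begin{equation*}
\sup_p \int |v(p,q)|\,dq + \sup_q \int |u(p,q)|\,dp \le 2L.
\end{equation*}
In particular, $|u|$ varies by at most $2L$ along $u$-rays, and $|v|$ varies by at most $2L$ along $v$-rays.
\end{lemma}

\begin{proof}
Denote the two suprema by $X$ and $Y$. By \eqref{eq:Modulus} we have $|u| \le f+X$ and $|v| \le g+Y$. Integration gives $X+Y \le L+\frac12(X+Y)$.
\end{proof}

\subsection{Stability along one ray}

On a single ray, \eqref{eq:Null} is the forced ordinary differential equation
\begin{equation}
\label{eq:ODE}
iz' = b + (|z|^2+\beta|b|^2)z.
\end{equation}
At amplitude $M$, a direct application of Gr\"onwall's lemma loses a factor $e^{CM^2}$. We need the following improvement.

\begin{lemma}
\label{lem:ODE}
Let $K$ be an interval with $|K| \le 1$, $q_0 \in K$, and $M \geq 1$. Let $z,\tilde z$ solve \eqref{eq:ODE} on $K$ with bounded forces $b,\tilde b$, and suppose that $|z|,|\tilde z| \le M+1$. Then
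\begin{equation*}
\sup_K |z-\tilde z| \lesssim \kappa M^2 \big( |z(q_0)-\tilde z(q_0)| + d(b,\tilde b) \big)
\end{equation*}
holds in each of the following cases:
\begin{itemize}
\item[(i)] $M\|b\|_{L^1} \le 1$, with $\kappa=1$;
\item[(ii)] $|z| \geq M-1$, $\|b\|_{BV} \le M$, and $\|b\|_{L^1}+\|b\|_{L^3} \le 1$, with $\kappa=1$;
\item[(iii)] $2(M+1)\|b\|_{L^\infty} \le \Lambda^2$ for some $1 \le \Lambda \le M$, with $\kappa=e^{\Lambda|K|}$.
\end{itemize}
\end{lemma}

\begin{proof}
We consider $q \geq q_0$; the other case is the same. Let $\Theta(q)=\int_{q_0}^q (|z|^2+\beta|b|^2)$ and $y=e^{i\Theta}z$, so that $y'=-ie^{i\Theta}b$. Define $\tilde\Theta$ and $\tilde y$ accordingly, and let $\Delta=\tilde\Theta-\Theta$, $Y=\tilde y-y$. Then
\begin{equation}
\label{eq:ODEDifference}
\begin{split}
Y' &= -ie^{i\tilde\Theta}(\tilde b-b) - ie^{i\Theta}b\,(e^{i\Delta}-1), \\
|\Delta'| &\le 2(M+1)|Y| + |\beta| \big||\tilde b|^2-|b|^2\big|,
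\end{split}
\end{equation}
and $|z-\tilde z| \le |Y|+(M+1)|\Delta|$. Write $e_0=|Y(q_0)|+d(b,\tilde b)$.

In case (iii), let $E=|\Delta|+2(M+1)\Lambda^{-1}|Y|$. By \eqref{eq:ODEDifference},
\begin{equation*}
E' \le \Lambda E + CM\big(|\tilde b-b|+\big||\tilde b|^2-|b|^2\big|\big).
\end{equation*}
Hence $E \lesssim Me^{\Lambda|K|}e_0$, and the claim follows.

In the other cases, let $G(q)=\int_{q_0}^q e^{i\Theta}b$. We claim that $|G| \lesssim M^{-1}$. This is clear in case (i). In case (ii) write $\Theta=M^2q+\Theta_1$, where $|\Theta_1'| \le 3M+|\beta||b|^2$. Integration by parts gives
\begin{equation*}
|G| \lesssim M^{-2}\|be^{i\Theta_1}\|_{BV} \lesssim M^{-2}\big(\|b\|_{BV}+M\|b\|_{L^1}+\|b\|_{L^3}^3\big) \lesssim M^{-1}.
\end{equation*}
Now we integrate the term $G'(e^{i\Delta}-1)$ in \eqref{eq:ODEDifference} by parts to find
\begin{equation*}
|Y(q)| \le e_0 + 2\sup|G| \int_{q_0}^q |\Delta'| \lesssim e_0 + \int_{q_0}^q |Y|.
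\end{equation*}
Gr\"onwall's lemma yields $|Y| \lesssim e_0$, and then $|\Delta| \lesssim Me_0$.
\end{proof}

\subsection{Overview of the argument}

Consider a plane wave in which $u$ has a large amplitude $M$ and $v$ has a small amplitude $a$. We refer to these components as \emph{pulse} and \emph{pump}. If the pulse is very narrow, then it hardly acts on the pump. A perturbation $\theta$ of its phase then behaves like an inverted pendulum:
\begin{equation*}
\partial_q^2\theta \approx \lambda^2 \sin\theta, \qquad \lambda^2=2aM.
\end{equation*}
So a perturbation of size $w$ becomes visible after a time of order $\lambda^{-1}\log(1/w)$. When the pulse afterwards crosses a second pulse which travels in the opposite direction, the mass term hands over a perturbation proportional to the width of the first pulse. The second pulse amplifies it with its own pump, and so on.

The pump oscillates with frequency $M^2$, so its $H^s$-norm is at most of order $aM^{2s} \sim \lambda^2M^{2s-1}$. For $s<\frac12$ this is small even for very large growth rates $\lambda$. We can therefore fit arbitrarily many stages into a fixed time interval. The perturbation enters at the narrowest pulse, and it disappears from the data as the number of stages tends to infinity.

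\section{A chain of unstable plane waves}
\label{section:Chain}

\subsection{Set-up}

For large integers $j$ let
\begin{equation*}
t_j=2^{-j}, \qquad M_j=2^{j^3}, \qquad w_j=2^{-j^5}, \qquad t_j'=t_j+w_j,
\end{equation*}
and
\begin{equation*}
I_j=[t_j,t_j'), \qquad K_j=[t_{j+1}',t_{j-1}), \qquad \ell_j=|K_j| \in [t_j,2t_j].
\end{equation*}
We define $\lambda_j>1/\ell_j$ and $a_j$ by
\begin{equation}
\label{eq:Lambda}
e^{\lambda_j\ell_j} = \frac{\lambda_j}{M_j^2w_{j+1}}, \qquad a_j=\frac{\lambda_j^2}{2M_j}.
\end{equation}
This determines $\lambda_j$, because $e^{\lambda\ell_j}/\lambda$ increases from $e\ell_j$ to infinity for $\lambda \geq 1/\ell_j$. For every fixed $n$ and all large $j$ we have
\begin{equation}
\label{eq:Parameters}
2^j \le \lambda_j \le 3^j, \qquad n^jM_j \le M_{j+1}, \qquad M_{j+2}^n w_{j+1} \le w_j \le M_{j+2}^{-n}.
\end{equation}
We fix a large $j_0$ and only use indices $j \geq j_0$. Let $J>j_0$ be odd. Implicit constants do not depend on $j_0$, $j$, or $J$. Definitions and statements are given for even $j$. For odd $j$ the roles of $(u,p)$ and $(v,q)$ are exchanged.

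\medskip

For even $j$ let $R_j=\overline{I_j}\times\overline{K_j}$ in the $(p,q)$-plane. On $R_j$ we consider the plane wave
\begin{equation}
\label{eq:PlaneWave}
(u,v)=(M_j,a_j)\,e^{i\Phi_j}, \qquad \Phi_j=\phi_j-k_j(p-t_j)-\omega_j(q-t_{j+1}'),
\end{equation}
where
\begin{equation*}
\omega_j=\frac{a_j}{M_j}+M_j^2+\beta a_j^2, \qquad k_j=\frac{M_j}{a_j}+a_j^2+\beta M_j^2.
\end{equation*}
This solves \eqref{eq:Null}, and $|\omega_j|+|k_j| \lesssim M_j^2$. The phases $\phi_j$ and unimodular numbers $\zeta_j$ are defined recursively by
\begin{equation}
\label{eq:Phases}
\zeta_J=1, \qquad e^{i\phi_j}=-i\zeta_{j+1}, \qquad \zeta_j=-ie^{i(\phi_j-\omega_j\ell_j)} \qquad (j_0 \le j<J).
\end{equation}

The upper right corner of $R_{j+1}$ is the lower left corner of $R_j$. Let $\Gamma$ be the polygonal line which starts at $(-\frac18,-\frac18)$, goes to the lower left corner of $R_{J-1}$, follows the diagonals of $R_{J-1},\ldots,R_{j_0}$, and ends at $(\frac18,\frac18)$. It is the graph of an increasing homeomorphism. We prescribe the plane waves on the diagonals, and zero on the first and the last segment of $\Gamma$. The moduli of these data are
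\begin{equation*}
f(p)=\sum_{j \text{ even}} M_j1_{I_j}+\sum_{j \text{ odd}} a_j1_{K_j}, \qquad
g(q)=\sum_{j \text{ odd}} M_j1_{I_j}+\sum_{j \text{ even}} a_j1_{K_j},
\end{equation*}
with sums over $j_0 \le j<J$. The values at the vertices of $\Gamma$ are chosen in accordance with these formulas; they affect only finitely many rays.

Lemma \ref{lem:Existence} provides a solution on $[-\frac18,\frac18]^2$, which we call the \emph{sideways solution}. It equals the plane wave on each $R_j$, and it vanishes on the rectangles spanned by the first and the last segment of $\Gamma$.

We take its trace on $p+q=0$ and extend this by zero. For $c \in [0,1]$ we add $c1_{I_J}(q)$ to the second component. Let $(u^c,v^c)$ be the bounded solution on $\Sigma$ with these Cauchy data. By uniqueness, $(u^0,v^0)$ agrees with the sideways solution on $D(\frac18,\frac18)$, which contains all $R_j$.

For $j_0 \le j \le J$, the \emph{$j$th pulse} consists of the $u$-rays with $p \in I_j$ if $j$ is even, and of the $v$-rays with $q \in I_j$ if $j$ is odd. All other rays are called \emph{regular}.

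\begin{lemma}
\label{lem:Size}
The sideways solution and the solutions $(u^c,v^c)$ satisfy the following estimates and their symmetric counterparts:
\begin{itemize}
\item[(a)] $\big||u|-M_j\big| \le 1$ on the $j$th pulse for even $j<J$, and $|u| \le 2$ on all other $u$-rays;
\item[(b)] $\|v\|_{L^1_q}+\|v\|_{L^3_q} \le 1$ along every $u$-ray;
\item[(c)] $M_j\int_{-p}^{t'_{j+1}}|v(p,q)|\,dq \le 1$ for even $j<J$ and $p \in I_j$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:Parameters}, we have $\|f\|_{L^1}+\|g\|_{L^1} \lesssim a_{j_0}$, and the $L^3$-norms of $f$ and $g$ tend to zero as $j_0 \to \infty$. We apply Lemma \ref{lem:Envelope} first on the square and then on $\Sigma$. This gives
\begin{equation}
\label{eq:Envelope}
|u|=f(p)+O(a_{j_0}), \qquad |v|=g(q)+c1_{I_J}(q)+O(a_{j_0}),
\end{equation}
with $c=0$ for the sideways solution. Now (a) and (b) follow.

For (c), consider the rectangle $[-\frac18,t_j']\times[-\frac18,t_{j+1}']$. Every ray in this rectangle meets $\Gamma$ or the lower edge of $R_j$. So Lemma \ref{lem:Envelope} applies to the sideways solution with
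\begin{equation*}
L \le M_jw_j+\sum_{l>j}(M_lw_l+a_l) \lesssim a_{j+1}.
\end{equation*}
In particular, the Cauchy data of $(u^c,v^c)$ in $D(t_j',t_{j+1}')$ have $L^1$-norm $O(a_{j+1})$, and we can apply Lemma \ref{lem:Envelope} once more on this triangle. In both cases the integral in (c) is $O(a_{j+1})$. Finally, $M_ja_{j+1} \le 9^{j+1}M_j/M_{j+1}$ tends to zero.
\end{proof}

\subsection{Propagation of the perturbation}

Fix $c \in [0,1]$, and let
\begin{equation*}
U=u^c-u^0, \quad V=v^c-v^0, \quad N_u=|u^c|^2-|u^0|^2, \quad N_v=|v^c|^2-|v^0|^2.
\end{equation*}
The following proposition says that every pulse leaves its pump with the same perturbation, up to a known phase and a small error.

\begin{proposition}
\label{prop:Propagation}
There is a constant $C_0=C_0(\beta)$ such that the following holds for large $j_0$. For even $j \in [j_0,J]$ and $p \in I_j$,
\begin{align}
\label{eq:H1}
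|U(p,q)|+|N_u(p,q)| &\le 10 \qquad (-p \le q \le t_{j-1}), \\
\label{eq:H2}
|U(p,t_{j-1})-c\zeta_j| &\le C_0t_j.
\end{align}
Moreover, $|V| \lesssim w_j$ on $I_j \times K_j$ if $j<J$. The symmetric statements hold for odd $j$.
\end{proposition}

\begin{proof}
We suppose that $C_0t_{j_0} \le \frac1{10}$. Implicit constants will not depend on $C_0$. We use downward induction on $j$.

Let $j=J$. In $D(t_{J-1},t_J')$ the solution $(u^0,v^0)$ vanishes, and $(u^c,v^c)$ has the data $(0,c1_{I_J})$. Both components are bounded by $2$ there, so $|\partial_pv^c| \lesssim 1$. Hence $V(t_{J-1},q)=c+O(t_J)$ for $q \in I_J$, and both claims follow.

Now let $j<J$. By symmetry we can suppose that $j$ is even. We abbreviate
\begin{equation*}
M=M_j, \quad a=a_j, \quad \lambda=\lambda_j, \quad w=w_{j+1}, \quad \eta=\sum_{l \geq j+2}M_l^2w_l.
\end{equation*}
By \eqref{eq:Parameters}, $\eta \le wM^{-10}$. For the pulses with index $l \geq j+2$ we use only Lemma \ref{lem:Size}(a). Together they contribute $O(\eta)$ to $d(u^c,u^0)$ along any $v$-ray, and to $d(v^c,v^0)$ along any $u$-ray.

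\medskip

\emph{Step 1: The incoming pump.} Let $A$ be the supremum of $|U|$ over the regular $u$-rays in $D(t_j,t_{j-1})$, and let $B$ be the supremum of $|V|$ over the regular $v$-rays in this triangle. These rays have length $O(t_j)$, and the two solutions have the same data on them. The $u$-rays cross only pulses with index at least $j+1$, and the $v$-rays cross only pulses with index at least $j+2$. We apply Lemma \ref{lem:ODE}(i) with amplitude parameter $1$, and use \eqref{eq:H1} for the $(j+1)$st pulse:
\begin{equation*}
A \lesssim t_jB+w+\eta, \qquad B \lesssim t_jA+\eta.
\end{equation*}
Hence $B \lesssim t_jw$. In particular,
\begin{equation}
\label{eq:IncomingPump}
|V(t_j,q)| \lesssim t_jw \qquad (q \in K_j).
\end{equation}

\emph{Step 2: Before the collision.} Define $A$ and $B$ in the same way for $D(t_j',t_{j+1})$. Let $A'$ be the supremum of $|U|$ over the $j$th pulse in this triangle. Now no ray crosses the $(j+1)$st pulse. By Lemma \ref{lem:Size}(c), Lemma \ref{lem:ODE}(i) also applies on the $j$th pulse. We obtain
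\begin{equation*}
A \lesssim t_jB+\eta, \qquad A' \lesssim M^2(B+\eta), \qquad B \lesssim t_jA+\eta+Mw_jA'.
\end{equation*}
Since $M^3w_j$ is small, $A' \lesssim M^2\eta$. Therefore,
\begin{equation}
\label{eq:BeforeCollision}
|U(p,t_{j+1})| \le w/M \qquad (p \in I_j).
\end{equation}

\emph{Step 3: The collision.} We work on $I_j\times\overline{I_{j+1}}$, where the two pulses cross. By \eqref{eq:Null} and \eqref{eq:Modulus},
\begin{equation*}
|\partial_qU|+|\partial_pV| \lesssim M_{j+1}^2(|U|+|V|), \qquad |\partial_pN_v| \lesssim M_{j+1}^2, \qquad |\partial_qu^0| \lesssim M_{j+1}^3.
\end{equation*}
The sides of the rectangle have length at most $w_j \le M_{j+1}^{-10}$. We use the induction hypothesis on its left edge, \eqref{eq:BeforeCollision} on its lower edge, and \eqref{eq:PlaneWave} on its upper edge. We find $|U|+|V| \lesssim 1$, and then
\begin{equation*}
V(p,q)=V(t_j,q)+O(M^{-1}), \qquad |N_v| \lesssim 1, \qquad u^0=Me^{i\phi_j}+O(M^{-1}).
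\end{equation*}
The difference $U$ satisfies
\begin{equation*}
i\partial_qU=V+\beta N_vu^0+O(M_{j+1}^2|U|).
\end{equation*}
Since $|I_{j+1}|=w$, this gives $|U| \lesssim Mw$. We integrate once more and use $e^{-i\phi_j}=i\bar\zeta_{j+1}$ to find
\begin{equation*}
e^{-i\phi_j}U(p,t_{j+1}')=\bar\zeta_{j+1}\int_{I_{j+1}}V(t_j,q)\,dq - i\beta M\int_{I_{j+1}}N_v(p,q)\,dq+O(w/M).
\end{equation*}
The second term is purely imaginary. Let $\sigma w$ be the real part of the first term. By the induction hypothesis,
\begin{equation}
\label{eq:Sigma}
|\sigma-c| \le C_0t_{j+1}.
\end{equation}
Since $N_u=2\Re(\overline{u^0}\,U)+|U|^2$, we conclude that on the lower edge of $R_j$
\begin{equation}
\label{eq:Kick}
N_u=2Mw\big(\sigma+O(M^{-1})\big), \qquad |U| \lesssim Mw.
\end{equation}

\emph{Step 4: Amplification.} On $R_j$ we write
\begin{equation*}
u^c=re^{i(\Phi_j+\theta)}, \qquad v^c=ae^{i\Phi_j}+V, \qquad \nu=\frac{M^2-r^2}{\lambda}=-\frac{N_u}{\lambda}.
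\end{equation*}
Here $r \geq M-1$, and $\theta$ is continuous in $q$ with $\theta=O(w)$ on the lower edge. Let $\rho_0=Mw/\lambda$. By \eqref{eq:Lambda} and \eqref{eq:Kick},
\begin{equation}
\label{eq:InitialPendulum}
\rho_0e^{\lambda\ell_j}=\frac1M, \qquad (\theta\pm\nu)(p,t_{j+1}')=\mp2\rho_0\big(\sigma+O(t_j)\big).
\end{equation}
From \eqref{eq:Null} and $\lambda^2=2aM$ we compute
\begin{equation}
\label{eq:Pendulum}
\begin{split}
\partial_q\theta &= \lambda\nu+\frac aM-\frac ar\cos\theta+O(|V|), \\
\partial_q\nu &= \lambda\frac rM\sin\theta+O\Big(\frac M\lambda|V|\Big).
\end{split}
\end{equation}

Let $\rho(q)=\sup_{p \in I_j}(|\theta|+|\nu|)$, which is a continuous function. We make the bootstrap assumption $\rho \le 4/M$. Note that
\begin{equation*}
|r-M| \le \lambda\rho/M, \qquad |U| \le M\rho, \qquad |N_u| \le \lambda\rho.
\end{equation*}
We apply Lemma \ref{lem:ODE}(i) to the $v$-rays in $R_j$. By \eqref{eq:IncomingPump},
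\begin{equation}
\label{eq:PumpDifference}
|V(p,q)| \lesssim t_jw+Mw_j\rho(q).
\end{equation}
We insert this into \eqref{eq:Pendulum} and expand $\sin\theta$ and $\cos\theta$. The result is
\begin{equation}
\label{eq:LinearPendulum}
\partial_q(\theta\pm\nu)=\pm\lambda(\theta\pm\nu)+O\big(M^{-1}\rho+t_j\rho_0\big).
\end{equation}
Recall that $|\theta|+|\nu|=\max_\pm|\theta\pm\nu|$ and $|\sigma| \le \frac{11}{10}$. By \eqref{eq:InitialPendulum} and Gr\"onwall's lemma,
\begin{equation*}
\rho(q) \le 3\rho_0e^{\lambda(q-t_{j+1}')} \le 3/M.
\end{equation*}
This closes the bootstrap on all of $R_j$. Together with Steps 2 and 3 it proves \eqref{eq:H1}, and \eqref{eq:PumpDifference} gives $|V| \lesssim w_j$.

It remains to evaluate $U$ at $q=t_{j-1}$. Duhamel's formula for \eqref{eq:LinearPendulum} and the bound for $\rho$ give
\begin{equation*}
\theta+\nu=-\frac2M\big(\sigma+O(t_j)\big), \qquad \theta-\nu=O\big(\rho_0+M^{-2}\big)=O(t_j/M).
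\end{equation*}
Hence $M\theta=-\sigma+O(t_j)$. By \eqref{eq:Phases} and $|k_j|w_j \le t_j$,
\begin{equation*}
U=e^{i\Phi_j}(re^{i\theta}-M)=e^{i\Phi_j}\big(-i\sigma+O(t_j)\big)=\sigma\zeta_j+O(t_j).
\end{equation*}
With \eqref{eq:Sigma} we find $|U-c\zeta_j| \le \frac12C_0t_j+Ct_j$. This is \eqref{eq:H2} for $C_0 \geq 2C$.
\end{proof}

\section{Uniform Sobolev estimates}
\label{section:Sobolev}

In this section $(u,v)=(u^c,v^c)$, and all estimates are uniform in $c$.

\subsection{Comparison of neighboring rays}

By finite speed of propagation the solution is supported in $|x| \le \frac14+t$. So it suffices to consider $p,q \in [-1,1]$. We divide the $p$-axis into \emph{cells} by the points $\pm\frac18$ and the endpoints of the intervals in the definition of $f$. We do the same on the $q$-axis with $g$, and there we add the cell $I_J$. On each axis there are only $O(1)$ cells other than the $I_j$ and $K_j$ with $j<J$. We call these the \emph{remaining} cells.

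For $p<p'$ let
\begin{equation*}
\Omega_t(p,p')=\int_{t-p'}^{t-p}\big(1+g(q)^2\big)\,dq.
\end{equation*}
This is additive in the interval $[p,p']$, and it is $O(1)$ because $\|g\|_{L^2} \lesssim 1$.

\begin{lemma}
\label{lem:Rays}
Let $p<p'$ lie in the same cell with $h=p'-p \le \frac14$, and let $(p,q),(p',q) \in \Sigma$. Then
\begin{equation*}
|u(p',q)-u(p,q)| \lesssim
\begin{cases}
\Omega_0(p,p') & \text{for the remaining cells,} \\
\Omega_0(p,p')+a_j\min(1,M_j^2h) & \text{for } K_j, \\
M_j^7h & \text{for } I_j, \text{ if } q \le t_{j+1}', \\
M_j^{10}h/w_{j+1} & \text{for } I_j \text{ and all } q.
\end{cases}
\end{equation*}
The symmetric statement holds for $v$.
\end{lemma}

\begin{proof}
Let $m=M_j$ if the cell is $I_j$ with $j<J$, and let $m=1$ otherwise. We integrate the equations for $\partial_pv$ and $\partial_p|v|^2$ between the two rays and use Lemma \ref{lem:Size}(a), (b). This gives the first of the following estimates, and the second is immediate from \eqref{eq:Null}:
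\begin{equation}
\label{eq:RayForces}
d\big(v(p,\cdot),v(p',\cdot)\big) \lesssim m^2h, \qquad |\partial_qu(p',q)| \lesssim m^3\big(1+g(q)^2\big).
\end{equation}
Both estimates also hold for the sideways solution.

We begin with the Cauchy data. They vanish on cells outside $[-\frac18,\frac18]$. Any other cell is contained in the base of a rectangle spanned by a segment of $\Gamma$. On the lower edge of this rectangle the sideways solution is explicit, and its values at $p$ and $p'$ differ by $O(e)$, where
\begin{equation*}
e=M_j^3h \ \text{ for } I_j, \qquad e=a_j\min(1,M_j^2h) \ \text{ for } K_j, \qquad e=0 \ \text{ for the remaining cells.}
\end{equation*}
We apply Lemma \ref{lem:ODE}(i) between this edge and $q=-p$, which is permitted by Lemma \ref{lem:Size}(b), (c). Then we move along the ray $p'$ from $q=-p$ to $q=-p'$. By \eqref{eq:RayForces} and $h \le \Omega_0(p,p')$,
\begin{equation*}
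|u(p',-p')-u(p,-p)| \lesssim m^2e+m^4\Omega_0(p,p').
\end{equation*}
This holds for every $c$, because the perturbation of the data is constant on cells. By \eqref{eq:RayForces}, $|u(p',-p)-u(p,-p)|$ obeys the same bound.

Now we apply Lemma \ref{lem:ODE}(i) forward from $q=-p$. This proves the first three estimates. For $I_j$ we use here that $\Omega_0(p,p')=h$, since $g$ vanishes on the negative axis.

We turn to the last estimate, so $p,p' \in I_j$ with $j$ even. By Proposition \ref{prop:Propagation}, $|v(p,q)| \le a_j+O(w_j)$ for $q \in K_j$. So Lemma \ref{lem:ODE}(iii) applies on $K_j$ with $\Lambda=\lambda_j+1$. By \eqref{eq:Lambda},
\begin{equation}
\label{eq:RaysPump}
|u(p',q)-u(p,q)| \lesssim M_j^9e^{\lambda_j\ell_j}h=\lambda_jM_j^7h/w_{j+1} \qquad (q \le t_{j-1}).
\end{equation}

For $q \geq t_{j-1}$ we use Lemma \ref{lem:ODE}(ii), so we have to bound the variation of $v(p,\cdot)$ in this range. It meets remaining cells, and cells $I_l$, $K_l$ with $l<j$. Since $p \le t_j' \le t_{l+1}'$, the first three estimates for $v$ apply. We sum them over a fine partition. The variation is $O(1)$ within a remaining cell, $O(1+a_lM_l^2)$ within $K_l$, and $O(M_l^7w_l)$ within $I_l$. The jumps between cells are bounded by Lemma \ref{lem:Size}(a). Altogether, in this range,
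\begin{equation*}
\|v(p,\cdot)\|_{BV} \le C\Big(1+\sum_{j_0 \le l<j}\lambda_l^2M_l\Big) \le M_j
\end{equation*}
by \eqref{eq:Parameters}. Hence the bound \eqref{eq:RaysPump} increases by at most a factor $O(M_j^2)$ for $q \geq t_{j-1}$.
\end{proof}

\subsection{Summation over the cells}

\begin{proposition}
\label{prop:Sobolev}
Let $0<s<\frac12$. As functions of $(t,x)$, the solutions satisfy
\begin{equation*}
\sup_{0 \le t \le 1/4}\big(\|u^c(t)\|_{H^s(\R)}+\|v^c(t)\|_{H^s(\R)}\big) \lesssim_s 1,
\end{equation*}
uniformly in $j_0$, $J$, and $c$.
\end{proposition}

\begin{proof}
By symmetry we consider only $u$. Fix $t$. Since $x=t-2p$, it suffices to estimate $F(p)=u(p,t-p)$. For a cell $Q$ let $F_Q=F1_Q$ and $S_Q(h)=\|F_Q(\cdot+h)-F_Q\|_{L^2}^2$. Recall that
\begin{equation*}
\|F_Q\|_{H^s}^2 \lesssim_s \|F_Q\|_{L^2}^2+\int_0^{1/4}h^{-1-2s}S_Q(h)\,dh.
\end{equation*}
If $p,p+h \in Q$, then \eqref{eq:RayForces} gives
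\begin{equation*}
|F(p+h)-F(p)| \lesssim m^3\Omega_t(p,p+h)+|u(p+h,t-p)-u(p,t-p)|,
\end{equation*}
and Lemma \ref{lem:Rays} applies to the last term. Since $\Omega_t \lesssim 1$, Fubini's theorem yields $\int_{-1}^1\Omega_t(p,p+h)^2\,dp \lesssim h$. The set of $p$ for which exactly one of $p$ and $p+h$ lies in $Q$ has measure at most $2\min(h,|Q|)$.

It follows that $S_Q(h) \lesssim h$ for the remaining cells, and
\begin{align*}
S_{K_j}(h) &\lesssim \min(h,t_j)+a_j^2\min(1,M_j^2h), \\
S_{I_j}(h) &\lesssim M_j^{20}w_j\min(1,h/w_{j+1}).
\end{align*}
So the remaining cells have $H^s$-norm $\lesssim_s 1$, and
\begin{align*}
\|F_{K_j}\|_{H^s}^2 &\lesssim_s t_j^{1-2s}+a_j^2M_j^{4s} \le 2^{-(1-2s)j}+81^j\,2^{-2(1-2s)j^3}, \\
\|F_{I_j}\|_{H^s}^2 &\lesssim_s M_j^{20}w_jw_{j+1}^{-2s}=2^{20j^3-j^5+2s(j+1)^5}.
\end{align*}
For $s<\frac12$ the square roots of the right-hand sides are summable in $j$.
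\end{proof}

\section{Proof of Theorem \ref{thm:Main}}
\label{section:Conclusion}

We now indicate the dependence on $J$ and write $\psi^c_J=(u^c,v^c)$, regarded as a function of $(t,x)$. For $0 \le t \le \frac14$ these functions are supported in $|x| \le \frac12$. By Proposition \ref{prop:Sobolev} they are uniformly bounded in $H^s$ for every $s<\frac12$. By the equation and the embedding $H^{1/3} \subseteq L^6$, they are uniformly Lipschitz in $t$ with values in $H^{-1}$.

By interpolation, the Arzel\`a--Ascoli theorem, and a diagonal argument, $\psi_J^0$ converges along a sequence of odd $J \to \infty$ to some $\psi^0$ in $C([0,\frac14],H^s)$ for all $s<\frac12$. Let $\psi_0=\psi^0(0)$. For each $c \in (0,1]$ we pass to a further subsequence, along which $\psi_J^c \to \psi^c$ in the same sense. The cubic terms converge in $C([0,\frac14],L^2)$, so every $\psi^c$ solves \eqref{eq:CME}. Since
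\begin{equation*}
\|\psi_J^c(0)-\psi_J^0(0)\|_{L^2} \lesssim w_J^{1/2} \to 0,
\end{equation*}
all $\psi^c$ have the initial value $\psi_0$.

By \eqref{eq:Envelope}, $\|\psi_0\|_{L^2} \to 0$ as $j_0 \to \infty$, whereas the bounds in Proposition \ref{prop:Sobolev} do not depend on $j_0$. By interpolation, $\|\psi_0\|_{H^{s_0}}<\varepsilon$ for large $j_0$.

\medskip

Next, we show (i). Let $c \neq c'$, and let $j \geq j_0$ be even. For all $J>j$, \eqref{eq:H2} gives
\begin{equation*}
|u^c-u^{c'}| \geq |c-c'|-2C_0t_j \quad \text{on } I_j\times\{t_{j-1}\}.
\end{equation*}
On $R_j$ we have $|\partial_qu^c|+|\partial_qu^{c'}| \lesssim M_j^3$. If $j$ is large in terms of $|c-c'|$, it follows that
\begin{equation*}
|u^c-u^{c'}| \geq \tfrac12|c-c'| \quad \text{on } E_j=I_j\times[t_{j-1}-M_j^{-4},t_{j-1}].
\end{equation*}
The subsequences chosen for $c$ and $c'$ may differ, so we compare each limit with $\psi^0$. The same estimates show that $|u^c-u^0|=c+O(t_j)$ on $E_j$, uniformly in $J$. The set $E_j$ has positive measure and does not depend on $J$. Hence the first components of the limits satisfy
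\begin{equation*}
|(\psi^c-\psi^0)_1|=c+O(t_j), \qquad |(\psi^{c'}-\psi^0)_1|=c'+O(t_j)
\end{equation*}
almost everywhere on $E_j$. Therefore $\psi^c \neq \psi^{c'}$ on $E_j$ for all large even $j$. Since $E_j \subseteq \{0<t \le 4t_j\}$, this proves (i).

\medskip

Finally, we show (ii). For fixed $J$ the function $\psi_J^c(0)$ is bounded and compactly supported. Its mollifications are uniformly bounded, and they converge to it in $H^s$ for every $s<\frac12$. By Lemma \ref{lem:Existence}, the corresponding smooth solutions are uniformly bounded on $\Sigma$. For two bounded solutions with compactly supported data we have
\begin{equation*}
\frac{d}{dt}\|\psi-\tilde\psi\|_{L^2}^2 \lesssim \big(\|\psi\|_{L^\infty}^2+\|\tilde\psi\|_{L^\infty}^2\big)\|\psi-\tilde\psi\|_{L^2}^2.
\end{equation*}
So there is a smooth solution within distance $1/J$ of $\psi_J^c$ in $C([0,\frac14],L^2)$, whose initial value lies in $C_c^\infty$ and is within distance $1/J$ of $\psi_J^c(0)$ in $H^{1/2-1/J}$. Letting $J \to \infty$ along the subsequence for $c$, we obtain (ii). \hfill $\Box$

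\section*{Appendix: Uniqueness at the endpoint}

\begin{proof}[Proof of Proposition \ref{prop:Endpoint}]
Let $\psi$ be a solution in the stated class. The right-hand sides of \eqref{eq:CME} are locally integrable. So $u$ and $v$ are absolutely continuous on almost every $u$-ray and $v$-ray, respectively, and \eqref{eq:Modulus} holds there. Hence
\begin{equation*}
|u(t,x)| \le |u(0,x-t)|+\int_0^t|v(\tau,x-t+\tau)|\,d\tau,
\end{equation*}
and similarly for $v$. We iterate these two inequalities. The remainder after $n$ steps is $O(T^n/n!)$ in $L^2$, and the other terms form a convergent series in $L^r$. Consequently,
\begin{equation*}
\|\psi(t)\|_{L^r} \lesssim e^t\|\psi_0\|_{L^r} \lesssim e^t\sqrt r\,\|\psi_0\|_{H^{1/2}} \qquad (2 \le r<\infty),
\end{equation*}
where we used the standard growth of the constant in the embedding $H^{1/2}(\R) \subseteq L^r(\R)$. In particular, the cubic terms lie in $L^\infty([0,T],L^2)$.

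Let $\psi,\tilde\psi$ be two solutions with data of $H^{1/2}$-norm at most $R$. Let $E=\|\psi-\tilde\psi\|_{L^2}^2$ and $W=|\psi|+|\tilde\psi|$. The energy identity and H\"older's inequality give for $r>1$
\begin{equation*}
E' \lesssim \int W^2|\psi-\tilde\psi|^2\,dx \le \|W\|_{L^{2r+2}}^{2+2/r}E^{1-1/r}.
\end{equation*}
Thus $E' \le CrE^{1-1/r}$ with $C=C(R,T,\alpha,\beta)$, and therefore
\begin{equation*}
E(t_0+\tau)^{1/r} \le E(t_0)^{1/r}+C\tau.
\end{equation*}
If $E(t_0) \le 4^{-r}$ and $C\tau \le \frac14$, then $E(t_0+\tau) \le 2^{-r}$. So $E(t_0+\tau) \le E(t_0)^{1/2}$ whenever $E(t_0)<\frac14$. Finitely many such steps cover $[0,T]$.

This proves uniqueness, and it shows that the solution depends H\"older continuously in $L^2$ on data from bounded subsets of $H^{1/2}$. Existence follows by approximating $\psi_0$ in $H^{1/2}$ by smooth data, since the corresponding solutions are Cauchy in $C([0,T],L^2)$ and bounded in $L^\infty([0,T],L^6)$.
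\end{proof}

\begin{thebibliography}{99}

\bibitem{AlbrittonBrueColombo2022}
D.~Albritton, E.~Bru\'e, and M.~Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. (2) \textbf{196} (2022), 415--455.

\bibitem{Candy2011}
T.~Candy, \emph{Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension}, Adv. Differential Equations \textbf{16} (2011), 643--666.

\bibitem{ChristCollianderTao2003}
M.~Christ, J.~Colliander, and T.~Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CoiculescuPalasek2025}
M.~P. Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, preprint, 2025.

\bibitem{Delgado1978}
V.~Delgado, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell--Dirac and other nonlinear Dirac equations in one space dimension}, Proc. Amer. Math. Soc. \textbf{69} (1978), 289--296.

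\bibitem{deSterke1998}
C.~M. de~Sterke, \emph{Theory of modulational instability in fiber Bragg gratings}, J. Opt. Soc. Amer. B \textbf{15} (1998), 2660--2667.

\bibitem{deSterkeSipe1994}
C.~M. de~Sterke and J.~E. Sipe, \emph{Gap solitons}, Progress in Optics \textbf{33} (1994), 203--260.

\bibitem{GoodmanWeinsteinHolmes2001}
R.~H. Goodman, M.~I. Weinstein, and P.~J. Holmes, \emph{Nonlinear propagation of light in one-dimensional periodic structures}, J. Nonlinear Sci. \textbf{11} (2001), 123--168.

\bibitem{HuhMoon2015}
H.~Huh and B.~Moon, \emph{Low regularity well-posedness for Gross--Neveu equations}, Commun. Pure Appl. Anal. \textbf{14} (2015), 1903--1913.

\bibitem{Lorenz1969}
E.~N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus \textbf{21} (1969), 289--307.

\bibitem{Pelinovsky2011}
D.~Pelinovsky, \emph{Survey on global existence in the nonlinear Dirac equations in one spatial dimension}, RIMS K\^oky\^uroku Bessatsu \textbf{B26} (2011), 37--50.

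\bibitem{SelbergTesfahun2010}
S.~Selberg and A.~Tesfahun, \emph{Low regularity well-posedness for some nonlinear Dirac equations in one space dimension}, Differential Integral Equations \textbf{23} (2010), 265--278.

\bibitem{ShenWang2026}
S.~Shen and Y.~Wang, \emph{Norm inflation for the cubic hyperbolic NLS on $\mathbb{T}^2$}, arXiv:2606.19309.

\bibitem{Vishik2018}
M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Parts I and II}, preprints, 2018.

\bibitem{Yudovich1963}
V.~I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\bibitem{ZhangZhao2015}
Y.~Zhang and Q.~Zhao, \emph{Global solution to nonlinear Dirac equation for Gross--Neveu model in $1+1$ dimensions}, Nonlinear Anal. \textbf{118} (2015), 82--96.

\end{thebibliography}

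\end{document}
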